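\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1.0in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{Claim}[theorem]{Claim}
\newtheorem{Lemma}[theorem]{Lemma}
\newtheorem*{conjecture*}{Conjecture}

\newcommand{\supp}{\operatorname{supp}}
\newcommand{\size}{\operatorname{size}}

\title{Superlinear complexity of $\times a$ and $\times b$ orbits,\\ and algebraic independence across bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $a,b\geq 2$ be multiplicatively independent integers. In 1970, Furstenberg conjectured that for every irrational number, the number of blocks of $n$ digits grows exponentially in at least one of the bases $a,b$. Host's Theorem and its extensions confirm this for typical points of invariant measures, but little is known about individual points. We prove that no irrational number has $O(n)$ blocks in both bases. More generally, irrational numbers of linear complexity in pairwise independent bases are algebraically independent. We also treat arbitrary algebraic bases, and morphic expansions of exponential growth. These results extend the theorem of Adamczewski and Bugeaud on the complexity of algebraic numbers, and the base change theorem of Adamczewski and Faverjon for automatic numbers.
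\end{abstract}

\section{Introduction}
\subsection{Background and main results}
For an integer $b\geq 2$ let $T_b(x)=bx \bmod 1$. Two numbers of modulus greater than $1$ are called \emph{independent} if no positive power of one equals a positive power of the other.

It is expected that if $a$ and $b$ are independent, then an irrational number cannot have a small orbit under both $T_a$ and $T_b$. Host's Theorem \cite{Host}, in the generality reached by Hochman and Shmerkin \cite{HS}, is a result of this kind: typical points of a $T_a$-ergodic measure of positive entropy equidistribute under $T_b$ for the Lebesgue measure. Algom \cite{Algom} proved that when $b>a$ the two orbits of such a point are even asymptotically independent. For \emph{every} point, the expected statement is the following.

\begin{conjecture*}[Furstenberg, \cite{Fur}]
If $a,b\geq 2$ are independent integers and $x$ is irrational, then
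$$\dim \overline{\{T_a^n x\}_{n\geq 0}}+\dim \overline{\{T_b^n x\}_{n\geq 0}}\geq 1 .$$
\end{conjecture*}

For a word $\mathbf d=d_1d_2\dots$ let $p(\mathbf d,n)$ be the number of distinct blocks of length $n$ in $\mathbf d$. The word has \emph{linear complexity} if $p(\mathbf d,n)=O(n)$. Examples are automatic sequences, fixed points of primitive substitutions, and codings of rotations and of interval exchanges. When $\mathbf d$ is the base $b$ expansion of $x \bmod 1$ we write $p_b(x,n)$. This is the number of $b$-adic intervals of length $b^{-n}$ visited by the $T_b$ orbit of $x$. So the Conjecture predicts that $p_a(x,n)+p_b(x,n)$ grows exponentially.

Shmerkin \cite{Shm} and Wu \cite{Wu} proved the Conjecture outside a set of dimension zero. Recently Hochman \cite{Hoc} showed that typical points of any non-atomic $T_a$-ergodic measure have dense $T_b$ orbits, even in zero entropy. These results do not apply to any prescribed number. For every irrational $x$, the Morse--Hedlund Theorem gives $p_b(x,n)\geq n+1$, and in 2017 Bugeaud and Kim \cite{BK} proved that
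$$p_a(x,n)+p_b(x,n)-2n\longrightarrow\infty .$$
Later, Adamczewski and Faverjon \cite{AF2} developed Mahler's method in several variables and showed that an irrational number cannot be automatic in both bases. To our knowledge, it has remained open whether $p_a(x,n)+p_b(x,n)$ can be $O(n)$. Our first result rules this out.

\begin{theorem}\label{T1}
Let $a,b\geq 2$ be independent integers. Then for every irrational $x$,
$$\limsup_{n\to\infty}\frac{p_a(x,n)+p_b(x,n)}{n}=\infty .$$
If $x$ is not a Liouville number, the quotient tends to infinity.
\end{theorem}

The first assertion says that irrational numbers $x_1,x_2$ of linear complexity in independent bases cannot satisfy $x_1=x_2$. Our main result is that they satisfy no algebraic equation at all. It holds for any number of bases, and these need not be integers.

\begin{theorem}\label{T2}
Let $\beta_1,\dots,\beta_k$ be pairwise independent algebraic numbers of modulus greater than $1$. For each $j$ let $\mathbf d^{(j)}$ be a word of linear complexity over a finite set of algebraic numbers, and let $x_j=\sum_{n\geq 1}d^{(j)}_n\beta_j^{-n}$.
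\begin{enumerate}
\item Each $x_j$ is either transcendental, or lies in the number field generated by $\beta_j$ and the letters of $\mathbf d^{(j)}$.
\item Those $x_j$ that are transcendental are algebraically independent.
\end{enumerate}
In particular, irrational numbers whose expansions in pairwise independent integer bases have linear complexity are algebraically independent.
\end{theorem}

Let us compare this with earlier work.
\begin{itemize}
\item For one integer base, Theorem \ref{T2} is the theorem of Adamczewski and Bugeaud \cite{AB}, who also treated Pisot and Salem bases. For general algebraic bases, part (1) was known for automatic words \cite{AF1} and for Sturmian words \cite{LOW}; see also \cite{Ngu}.
\item Algebraic independence of automatic numbers in independent bases is due to Adamczewski and Faverjon \cite{AF2}. Their method relies on the functional equations satisfied by automatic series, and it applies to all Mahler functions. Words of linear complexity form an uncountable family, and in general satisfy no such equation.
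\end{itemize}
The bases are only assumed to be independent in pairs, so $2,3,6$ is an admissible triple. In Section \ref{S6} we prove a stronger statement for morphic words of exponential growth, whose complexity can be quadratic, and an analogue of Theorem \ref{T1} for integers. Our proofs are ineffective and give no rate in Theorem \ref{T1}. The exponential growth predicted by Furstenberg remains open.

\subsection{On compressible numbers and the proof of Theorem \ref{T2}}
Linear complexity is not preserved by sums and products, so we work with a larger class of numbers that is a ring. Fix a number field $K\subset\mathbb C$, and let $h$ be the logarithmic height on $K$ (see Section \ref{S21}). A \emph{semigroup of bases} is a multiplicative semigroup $\Sigma\subset K$ generated by $1$ and by finitely many numbers of modulus greater than $1$. We allow $\Sigma=\{1\}$, and we write $\langle\beta\rangle=\{1,\beta,\beta^2,\dots\}$.

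Let $\mathcal L\subseteq\mathbb N$ be an infinite set of scales. We say that $x\in\mathbb C$ is \emph{$\Sigma$-compressible along $\mathcal L$} if there are a constant $C$, a function $N:\mathbb N\to\mathbb N$, and sets $\mathcal D_\ell\subset K$, called dictionaries, such that for every $\ell\in\mathcal L$:
\begin{enumerate}
\item The set $\mathcal D_\ell$ has at most $C$ elements, each of height at most $C\ell$.
\item For every $T\in\mathbb N$, the number $x$ is within $e^{-T\ell}$ of a sum of at most $N(T)$ terms of the form $A/\sigma$, with $A\in\mathcal D_\ell$ and $\sigma\in\Sigma$.
\end{enumerate}
The dictionary may not depend on $T$, and the bound on the number of terms may not depend on $\ell$. Let $\mathcal C(\Sigma)$ be the set of numbers that are $\Sigma$-compressible along $\mathbb N$. Taking unions and products of dictionaries shows that $\mathcal C(\Sigma)$ is a ring containing $K$. Let $\mathcal K(\Sigma)$ be its field of fractions. Values of words of linear complexity in base $\beta$ belong to $\mathcal C(\langle\beta\rangle)$, by Lemma \ref{Lwords} below, and Theorem \ref{T2} is deduced from the following result.

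\begin{theorem}\label{T3}
Let $\beta\in K$ with $|\beta|>1$, and let $\Sigma$ be a semigroup of bases that contains no positive power of $\beta$. If $x\in\mathcal K(\langle\beta\rangle)$ is algebraic over $\mathcal K(\Sigma)$, then $x\in K$.
\end{theorem}

Here is an outline of the proof. At scale $\ell$, an algebraic equation between compressible numbers yields a very small value of a sum $\sum_j A_jP_j$. The $A_j$ come from the dictionaries, and the $P_j$ are sums of $S$-units. A direct application of the Subspace Theorem loses the height of $A_j$ once for each term of $P_j$, which is too much. In Section \ref{S3} we prove two estimates in which the loss is independent of the number of terms. They turn the numerical equation into an approximate identity between Laurent polynomials.

In Section \ref{S4} we grade these polynomials so that $\beta$ has degree zero and the inverses of the generators of $\Sigma$ have positive degree. From the terms of low degree we build a polynomial over $K$, of bounded degree and of height $O(\ell)$, that is extremely small at $x$. This works at every large scale, so $x$ is algebraic by Gelfond's criterion. One more application of Section \ref{S3} gives $x\in K$.

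In Section \ref{S3} a single relation is multiplied by a large box of monomials before the Subspace Theorem is applied. We borrow this device from Bugeaud, Corvaja and Zannier \cite{BCZ} and from the theory of moving targets \cite{RV}. Claim \ref{CA} is close in spirit to the results of Corvaja and Zannier on power series at $S$-unit points \cite{CZ1,CZ2}.

\medskip
\textbf{Notation} We write $\mathbb N=\{1,2,\dots\}$. The \emph{value} in base $\beta$ of a finite or infinite word $d_1d_2\dots$ is $\sum d_n\beta^{-n}$. The standard bilinear form is denoted by $f\cdot g$.

\section{Preliminaries}
\subsection{Heights and Diophantine approximation}\label{S21}
Let $w_0$ be the place of $K$ given by the inclusion $K\subset\mathbb C$. We normalize the absolute values $|\cdot|_w$ so that the product formula holds and $|\cdot|_{w_0}$ is the usual modulus. Put $h(y)=\sum_w\log^+|y|_w$. Then $h(1/y)=h(y)$ for $y\neq 0$, and both $h(yy')$ and $h(y+y')$ are at most $h(y)+h(y')+O(1)$. For $X\in K^n\setminus\{0\}$ put $|X|_w=\max_k|X_k|_w$ and $h_{\mathbb P}(X)=\sum_w\log|X|_w$. Let $K'$ be the field of algebraic numbers lying in the closure of $K$ in $\mathbb C$.

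We use two results as black boxes. The first is the Subspace Theorem of Schmidt and Schlickewei.

\begin{theorem}[\cite{BG}, Theorem 7.2.2]\label{Tsub}
Let $n\geq2$ and $\epsilon>0$, and let $S$ be a finite set of places of $K$. For each $w\in S$ let $\Lambda_{w,1},\dots,\Lambda_{w,n}$ be linearly independent linear forms in $n$ variables, with coefficients in $K$, or in $K'$ if $w=w_0$. Then all $X\in K^n$ outside a finite union of proper subspaces satisfy
$$\sum_{w\in S}\sum_{k=1}^n\log\frac{|\Lambda_{w,k}(X)|_w}{|X|_w}\geq-(n+\epsilon)\,h_{\mathbb P}(X).$$
\end{theorem}

The second is its well known consequence for unit equations.

\begin{theorem}[\cite{Eve}, \cite{PS}]\label{Tunit}
Let $G\subset\mathbb C^*$ be a finitely generated group and let $c_1,\dots,c_n\in\mathbb C^*$. Up to scaling, the equation $\sum c_kg_k=0$ has finitely many solutions in $G^n$ with no vanishing proper subsum.
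\end{theorem}

We also need Gelfond's criterion in bounded degree, and we recall its proof.

\begin{Lemma}\label{Lgel}
Let $x\in\mathbb C$ and $C,D\geq1$. Suppose that for every $T$ and all large $\ell\in\mathbb N$ there is a non-zero $Q\in K[X]$ of degree at most $D$, with coefficients of height at most $C\ell$, such that $|Q(x)|\leq e^{-T\ell}$. Then $x$ is algebraic.
\end{Lemma}
\begin{proof}
Implied constants will not depend on $T$ or $\ell$. Clear the denominators of $Q$ and multiply it by its conjugates. This gives a non-zero integer polynomial of degree at most $D'=D[K:\mathbb Q]$, with coefficients bounded by $e^{O(\ell)}$, and of modulus at most $e^{-T\ell+O(\ell)}$ at $x$. For large $T$, one of its primitive irreducible factors $P_\ell$ satisfies $|P_\ell(x)|\leq e^{-T\ell/D'+O(\ell)}$. The coefficients of $P_\ell$ are again bounded by $e^{O(\ell)}$.

The resultant of $P_\ell$ and $P_{\ell+1}$ is an integer of the form $UP_\ell+VP_{\ell+1}$, where $U,V$ have bounded degree and coefficients bounded by $e^{O(\ell)}$. Fix $T$ large and evaluate at $x$. We find that the resultant vanishes for all large $\ell$. So $P_\ell$ is eventually constant up to sign, and it vanishes at $x$.
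\end{proof}

\subsection{Words of linear complexity}
The next Lemma rests on the familiar fact that the Rauzy graphs of a word of low complexity have few branchings.

\begin{Lemma}\label{Lwords}
Let $\beta\in K$ with $|\beta|>1$, let $\mathbf d$ be an infinite word over a finite subset of $K$, and let $x$ be its value in base $\beta$. If $p(\mathbf d,2\ell)\leq C\ell$, then
\begin{equation}\label{Eword}
x=\sum_{t\geq0}A_t\beta^{-t},
\end{equation}
where the $A_t\in K$ take at most $C+1$ non-zero values, and among any $\ell$ consecutive positive integers $t$ at most $2C$ have $A_t\neq0$. Moreover $h(A_t)=O(\ell)$ and $|A_t|=O(1)$, with constants depending only on $C$, $\beta$, $K$ and the alphabet.

In particular, if $p(\mathbf d,2\ell)\leq C\ell$ for all $\ell\in\mathcal L$, then $x$ is $\langle\beta\rangle$-compressible along $\mathcal L$.
\end{Lemma}
\begin{proof}
Choose $n\in[\ell,2\ell)$ with $p(\mathbf d,n+1)-p(\mathbf d,n)\leq C$. Call a block of length $n+1$ \emph{periodic} if it has a period at most $n/2$. A block $u=u_1\dots u_n$ has at most one periodic extension to the right. Indeed, if $uc$ and $uc'$ have periods $r,r'\leq n/2$, then
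$$c=u_{n+1-r}=u_{n+1-r-r'}=u_{n+1-r'}=c'.$$
For each block $u$ of length $n$ in $\mathbf d$, select one right extension $uc$ that occurs in $\mathbf d$, choosing the periodic one if it occurs. At most $C$ blocks of length $n+1$ in $\mathbf d$ are not selected. None of these is periodic, so two occurrences of any one of them are more than $n/2$ apart.

Let $W(u)$ be the infinite word obtained from $u$ by repeatedly following the selected extensions, and let $\psi(u)$ be its value. The word $W(u)$ is eventually periodic, and its preperiod and period add up to at most $p(\mathbf d,n)\leq C\ell$. Hence $\psi(u)\in K$ and $h(\psi(u))=O(\ell)$. Clearly $|\psi(u)|=O(1)$.

Write $\psi_t=\psi(d_{t+1}\dots d_{t+n})$, and put
$$A_0=\psi_0,\qquad A_t=d_t+\psi_t-\beta\psi_{t-1}\quad(t\geq1).$$
Then \eqref{Eword} holds by telescoping. For $t\geq1$, the number $A_t$ depends only on the block $d_t\dots d_{t+n}$, and it vanishes when this block is selected. This proves the first assertion. For the last one, truncate \eqref{Eword} at $t=J\ell$. This leaves $O(J)$ non-zero terms and an error $O(|\beta|^{-J\ell})$.
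\end{proof}

\subsection{Passing to the limit along a sequence of scales}\label{S23}
Fix a finitely generated group $G\subset K^*$. Fix also a finite set of places $S$, containing the archimedean ones, such that $|g|_w=1$ for all $g\in G$ and $w\notin S$.

Let $\ell_i\to\infty$. To avoid passing to subsequences repeatedly, we fix a non-principal ultrafilter on $\mathbb N$. Limits in $i$ and the words ``almost all $i$'' refer to this ultrafilter, and sequences that agree for almost all $i$ are identified. The sequences of complex numbers then form a field, which contains $\mathbb C$ as the constant sequences. A sequence with finitely many values is constant.

For a sequence $y=(y_i)$ in $K$ and for $w\in S$, put
$$H(y)=\lim_i\frac{h(y_i)}{\ell_i},\qquad v_w(y)=-\lim_i\frac{\log|y_i|_w}{\ell_i}.$$
We write $v=v_{w_0}$, and define $v$ by the same formula for sequences in $\mathbb C$. All the sequences below have $v>-\infty$. They satisfy $v(yy')=v(y)+v(y')$ and $v(y+y')\geq\min(v(y),v(y'))$, and non-zero constants have $v=0$.

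Let $L$ be the field of sequences in $K$ with $H(y)<\infty$. We call $H(y)$ the height of $y$. It vanishes on $K$, it is subadditive under sums and products, and it is invariant under inversion. For $y\in L\setminus\{0\}$,
\begin{equation}\label{Eliou}
\sum_{w\in S}\max(v_w(y),0)\leq H(y),\qquad\sum_{w\in S}\max(-v_w(y),0)\leq H(y).
\end{equation}

A \emph{monomial} is an element of $L$ whose terms lie in $G$. Let $\Gamma$ be the group of monomials modulo the constant ones. It is torsion free, since a sequence with a constant power takes finitely many values. The functions $v_w$ and $H$ are well defined on $\Gamma$, and
\begin{equation}\label{Eprod}
\sum_{w\in S}v_w(\gamma)=0,\qquad H(\gamma)=\sum_{w\in S}\max(-v_w(\gamma),0)\qquad(\gamma\in\Gamma).
\end{equation}
Monomials from distinct classes are linearly independent over $\mathbb C$. Indeed, in a shortest relation no proper subsum vanishes, so by Theorem \ref{Tunit} the ratios of the monomials involved would be constant.

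Let $R\subset L$ be the $K$-span of the monomials, let $F\subseteq L$ be the field of fractions of $R$, and let $R'$ be the $K'$-span of the monomials. By the previous paragraph, every $P\in R'$ has a well defined finite support $\supp P\subset\Gamma$. Let $\size P$ be the maximum of $H$ on $\supp P$, with $\size 0=0$. Estimating at each place separately gives
\begin{equation}\label{Esize}
H(P)\leq|S|\cdot\size P\qquad(P\in R),
\end{equation}
however many terms $P$ has.

In this language the Subspace Theorem takes the following form.

\begin{Lemma}\label{Lsub}
Let $A_1,\dots,A_m\in L$ and $\eta=\sum_jH(A_j)$. Let $X_1,\dots,X_n$ be linearly independent over $K$, each being the product of a monomial and some $A_j$. Then, for any forms $\Lambda_{w,k}$ as in Theorem \ref{Tsub},
$$\sum_{w\in S}\sum_{k=1}^nv_w\big(\Lambda_{w,k}(X)\big)\leq n\eta .$$
\end{Lemma}
\begin{proof}
For $n=1$ this follows from \eqref{Eliou} and \eqref{Eprod}. Let $n\geq2$ and $\epsilon>0$. By linear independence, the $i$-th term $X^{(i)}\in K^n$ of $X$ avoids the exceptional subspaces of Theorem \ref{Tsub} for almost all $i$. For such $i$,
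$$-\sum_{w\in S}\sum_k\log|\Lambda_{w,k}(X^{(i)})|_w\leq n\sum_{w\notin S}\log|X^{(i)}|_w+\epsilon\,h_{\mathbb P}(X^{(i)}).$$
Monomials are units outside $S$, so the sum over $w\notin S$ is at most $\sum_jh(A_{j,i})$. Also $h_{\mathbb P}(X^{(i)})=O(\ell_i)$ for almost all $i$. Divide by $\ell_i$, pass to the limit, and let $\epsilon\to0$.
\end{proof}

\section{Some properties of linear forms over sums of $S$-units}\label{S3}
We keep the notation of Section \ref{S23}, and study sums $\sum_{j=1}^mA_jP_j$ with $A_j\in L\setminus\{0\}$ and $P_j\in R'$, the $P_j$ not all zero. Write
$$\eta=\sum_jH(A_j),\qquad E=\bigcup_j\supp P_j .$$

The next two proofs use the same construction. Choose monomials $t_1,\dots,t_r$ whose classes form a basis of a subgroup of $\Gamma$ containing $E$, and identify this subgroup with $\mathbb Z^r$. The $t_k$ are algebraically independent, and the $P_j$ are Laurent polynomials in them. Let $\Delta\subset\mathbb Z^r$ be a large cube, and let $\Delta'=\{\alpha:\alpha+E\subseteq\Delta\}$. Then $|\Delta'|/|\Delta|\to1$ as the cube grows. Put
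$$X_{\alpha,j}=t^\alpha A_j\qquad(\alpha\in\Delta,\ 1\leq j\leq m).$$
By \eqref{Eliou} and \eqref{Eprod},
\begin{equation}\label{Etotal}
\sum_{w\in S}\sum_{\alpha,j}v_w(X_{\alpha,j})\geq-|\Delta|\eta .
\end{equation}
For $\alpha\in\Delta'$, expanding the $P_j$ writes $t^\alpha\sum_jA_jP_j$ as a linear form $\Lambda_\alpha(X)$ with constant coefficients.

For $w\in S$, order the pairs $(\alpha,j)$ by increasing $v_w(t^\alpha)$, breaking ties lexicographically. This order is invariant under translation of $\alpha$. Let $(\alpha_w,j_w)$ be the first pair with $\alpha_w\in\supp P_{j_w}$, so that $v_w(t^{\alpha_w})=\min_Ev_w$. Then the first variable occurring in $\Lambda_\alpha$ is $X_{\alpha+\alpha_w,j_w}$. We call it the \emph{$w$-pivot} of $\Lambda_\alpha$. Distinct forms have distinct $w$-pivots.

\begin{Claim}\label{CA}
If $A_1,\dots,A_m$ are linearly independent over $F$, then
$$v\Big(\sum_jA_jP_j\Big)\leq\min_Ev+(m+2)\eta .$$
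\end{Claim}
\begin{proof}
Let $\delta=\sum_jA_jP_j$. The $m|\Delta|$ elements $X_{\alpha,j}$ are linearly independent over $K$. At each place $w\neq w_0$ take the coordinate forms. At $w_0$ take the coordinate forms, but for each $\alpha\in\Delta'$ replace the $w_0$-pivot of $\Lambda_\alpha$ by $\Lambda_\alpha$ itself. This system is triangular, hence linearly independent.

Each replacement changes the sum in \eqref{Etotal} by $v(\delta)-\min_Ev-v(A_{j_{w_0}})$, and $v(A_{j_{w_0}})\leq\eta$. So Lemma \ref{Lsub} gives
$$-|\Delta|\eta+|\Delta'|\Big(v(\delta)-\min_Ev-\eta\Big)\leq m|\Delta|\eta .$$
Divide by $|\Delta|$ and let the cube grow.
\end{proof}

We cannot expect the elements of our dictionaries to be independent over $F$. The next Claim shows that their relations have controlled size.

\begin{Claim}\label{CB}
Suppose that $A_1,\dots,A_m\in L\setminus\{0\}$ are linearly dependent over $F$, and that every proper subfamily is independent. Then there is a relation $\sum_jA_jP_j=0$ with $P_j\in R\setminus\{0\}$ and $\size P_j\leq(m+2)\eta$ for all $j$.
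\end{Claim}
\begin{proof}
The relation over $F$ is unique up to a scalar, and all its coefficients are non-zero. Clear denominators, and choose $t_1,\dots,t_r$ as above. Divide by the greatest common divisor of the coefficients in the factorial ring $K[t_1^{\pm1},\dots,t_r^{\pm1}]$, and then by a suitable $t^\alpha$. We obtain a relation $(P_j)$ with coprime entries and with $0\in E$.

Every relation over this Laurent ring has the form $(QP_j)$ for a Laurent polynomial $Q$. The highest and lowest degrees in each variable are additive under multiplication. So all the $QP_j$ are supported in the cube $\Delta$ if and only if $Q$ is supported in $\Delta'$. It follows that the $K$-span $V$ of the $X_{\alpha,j}$ has dimension $m|\Delta|-|\Delta'|$.

Fix $w\in S$. The equations $\Lambda_\alpha(X)=0$ express each $w$-pivot in terms of later variables. Hence the $X_{\alpha,j}$ that are not $w$-pivots span $V$, and by counting they form a basis $\mathcal B_w$. Use $\mathcal B_{w_0}$ as coordinates in Lemma \ref{Lsub}. Each $\mathcal B_w$ is given by a system of linearly independent forms over $K$ in these coordinates. By \eqref{Etotal} and \eqref{Eprod},
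$$m|\Delta|\eta\ \geq\ \sum_{w\in S}\sum_{Y\in\mathcal B_w}v_w(Y)\ \geq\ -|\Delta|\eta-|\Delta'|\sum_{w\in S}\Big(\min_Ev_w+v_w(A_{j_w})\Big).$$
By \eqref{Eliou}, $\sum_wv_w(A_{j_w})\leq\eta$. Letting the cube grow, we get
$$\sum_{w\in S}\max_E(-v_w)\leq(m+2)\eta .$$
Since $0\in E$, the left hand side is at least $H(\gamma)$ for every $\gamma\in E$, by \eqref{Eprod}.
\end{proof}

\begin{Lemma}\label{Lbasis}
For every $n$ there is a constant $C(n)$ with the following property. Let $\mathcal D\subset L$ consist of at most $n$ elements, each of height at most $n$. Then there are $e_1,\dots,e_m\in\mathcal D$, linearly independent over $F$, and $Q\in R\setminus\{0\}$, such that every $A\in\mathcal D$ satisfies
$$QA=\sum_je_jM_j(A),\qquad M_j(A)\in R,$$
where $Q$ and all the $M_j(A)$ have size at most $C(n)$.
\end{Lemma}
\begin{proof}
Let $e_1,\dots,e_m$ be a maximal independent subfamily. Each of the other non-zero $A\in\mathcal D$ forms a minimal dependent family together with some of the $e_j$. Apply Claim \ref{CB} to this family, and let $Q_A\neq0$ be the coefficient of $A$ in the resulting relation. Take $Q=\prod_AQ_A$, and use that size is subadditive under products.
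\end{proof}

\section{Proof of Theorem \ref{T3}}\label{S4}
Let $\beta$ and $\Sigma$ be as in Theorem \ref{T3}. Let $G$ be the group they generate, and choose $S$ as in Section \ref{S23}.

We first construct the grading. Let $c_1,c_2,\dots$ be the finitely many generators of $\Sigma$ other than $1$. In $G\otimes\mathbb Q$, no non-trivial non-negative combination of them lies on the line spanned by $\beta$. Otherwise we would have $\prod c_k^{n_k}=\beta^n$ with integers $n_k\geq0$, not all zero, and comparing moduli would give $n>0$. By Gordan's theorem of the alternative, there is therefore a homomorphism $\varphi:G\to\mathbb R$ such that
$$\varphi(\beta)=0,\qquad\varphi(1/c_k)>0\quad\text{for all }k.$$
The map $g\mapsto(\log|g|_w)_{w\in S}$ has finite kernel and discrete image, so $\varphi$ is a real linear combination of its coordinates.

Given a sequence of scales, put $\varphi(\gamma)=\lim_i\varphi(\gamma_i)/\ell_i$ for $\gamma\in\Gamma$. Let $\Gamma_\beta$ and $\Gamma_\Sigma$ be the sets of classes of monomials $(1/\sigma_i)$ with $\sigma_i\in\langle\beta\rangle$ and with $\sigma_i\in\Sigma$, respectively. For a constant $C_1$ that does not depend on the scales,
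\begin{equation}\label{Ephi}
|\varphi|\leq C_1H\ \text{ on }\Gamma,\qquad\varphi=0\ \text{ on }\Gamma_\beta,\qquad C_1^{-1}H\leq\varphi\leq C_1v\ \text{ on }\Gamma_\Sigma .
\end{equation}
The last inequalities hold because $h(\sigma)$, $\varphi(1/\sigma)$ and $\log|\sigma|$ are all comparable to $\sum n_k$ when $\sigma=\prod c_k^{n_k}$.

We call $\varphi(\gamma)$ the \emph{degree} of $\gamma$. This makes $R$ a graded domain. In particular, the lowest degree in a product is the sum of the lowest degrees in the factors. Let $R_0$ be the subring of elements that are homogeneous of degree zero.

The main step is to replace the $\Sigma$-compressible coefficients of a linear relation by elements of $K$ of small height.

\begin{Claim}\label{Cmain}
Let $y_0,\dots,y_D$ be $\langle\beta\rangle$-compressible along $\mathcal L$, and let $z_0,\dots,z_D$ be $\Sigma$-compressible along $\mathcal L$ and not all zero. Suppose that $\sum_ky_kz_k=0$. Then there is a constant $C$ such that for every $T$ and all large $\ell\in\mathcal L$ there are $z'_0,\dots,z'_D\in K$, not all zero, with
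$$h(z'_k)\leq C\ell,\qquad\Big|\sum_ky_kz'_k\Big|\leq e^{-T\ell}.$$
\end{Claim}
\begin{proof}
Fix $T\in\mathbb N$ and a sequence $\ell_i\to\infty$ in $\mathcal L$. In this proof, ``bounded'' and $O(\cdot)$ refer to constants that depend neither on $T$ nor on the sequence. It suffices to find $z'\in L^{D+1}\setminus\{0\}$ such that
\begin{equation}\label{Egoal}
H(z'_k)=O(1),\qquad v\Big(\sum_ky_kz'_k\Big)\geq T-O(1).
\end{equation}
Indeed, take $C$ larger than both implied constants. If the Claim failed for some $T$ at infinitely many $\ell$, then \eqref{Egoal}, applied along these scales with a larger $T$, would give a contradiction.

\emph{Step 1: passing to an identity in $R$.} Merging dictionaries, we obtain a bounded number of elements $A_1,\dots,A_r,B_1,\dots,B_r\in L$, of bounded height, and approximations
$$\tilde y_k=\sum_\mu A_\mu f_{k\mu},\qquad\tilde z_k=\sum_\nu B_\nu g_{k\nu},\qquad v(y_k-\tilde y_k)\geq T,\quad v(z_k-\tilde z_k)\geq T.$$
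Here $f_{k\mu},g_{k\nu}\in R$ are supported in $\Gamma_\beta$ and in $\Gamma_\Sigma$, respectively. We have discarded the terms $A/\sigma$ with $H(\sigma)=\infty$, since they have $v=\infty$. Note that $v(\sum_k\tilde y_k\tilde z_k)\geq T$, and that
\begin{equation}\label{Enonzero}
v(\tilde z_k)=0\quad\text{for some }k.
\end{equation}
We regard $f=(f_{k\mu})$ and $g=(g_{k\nu})$ as vectors in $R^n$, where $n=(D+1)r$.

Apply Lemma \ref{Lbasis} to the elements $A_\mu B_\nu$ and $B_\nu$. It gives $F$-independent $e_1,\dots,e_m$ and $Q\neq0$ with
$$QA_\mu B_\nu=\sum_je_jM^j_{\mu\nu},\qquad QB_\nu=\sum_je_jZ^j_\nu,$$
where $Q,M^j_{\mu\nu},Z^j_\nu\in R$ have bounded size. By \eqref{Esize} they also have bounded height. For $u\in F^n$ define
$$(M^ju)_{k\mu}=\sum_\nu M^j_{\mu\nu}u_{k\nu},\qquad Z_{j,k}(u)=\sum_\nu Z^j_\nu u_{k\nu},\qquad\zeta_k(u)=\sum_\nu B_\nu u_{k\nu}.$$
Then $\zeta_k(g)=\tilde z_k$, and for every $u$,
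\begin{equation}\label{Eid}
Q\sum_k\tilde y_k\,\zeta_k(u)=\sum_je_j\,(f\cdot M^ju),\qquad Q\,\zeta_k(u)=\sum_je_jZ_{j,k}(u).
\end{equation}
Take $u=g$ in the first identity. By Claim \ref{CA}, every $\gamma$ in the support of some $f\cdot M^jg$ has $v(\gamma)\geq T-O(1)$.

For $\tau\in\mathbb R$ let $\rho_{j,\tau}\in R^n$ be the homogeneous part of $M^jg$ of degree $\tau$. The entries of $f$ lie in $R_0$, so $f\cdot\rho_{j,\tau}$ is the part of $f\cdot M^jg$ of degree $\tau$. Therefore
\begin{equation}\label{Erho}
v(f\cdot\rho_{j,\tau})\geq T-O(1)\quad\text{for all }j,\tau .
\end{equation}
For a parameter $s\geq1$ define two subspaces of $F^n$:
$$V=\operatorname{span}_F\{\rho_{j,\tau}:\ 1\leq j\leq m,\ \tau\leq s\},\qquad U=\{u:\ M^ju\in V\text{ for all }j\}.$$

\emph{Step 2: if $s$ is a large enough constant, then some $\zeta_k$ does not vanish on $U$.} In this step the implied constants are also independent of $s$. Suppose that all the $\zeta_k$ vanish on $U$. By \eqref{Eid} and the independence of the $e_j$, so do all the forms $Z_{j,k}$. Let $Z$ be one of them.

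Dividing each non-zero $\rho_{j,\tau}$ by a monomial of degree $\tau$ shows that $V$ is spanned by vectors in $R_0^n$. Hence its annihilator is spanned by vectors $\psi\in R_0^n$. The space $U$ is the common kernel of the corresponding forms
$$\Lambda(u)=\psi\cdot M^ju .$$
The coefficients of these forms, and those of $Z$, involve only degrees in a bounded interval. Also, $\Lambda(g)=\sum_{\tau>s}\psi\cdot\rho_{j,\tau}$ involves only degrees greater than $s$.

Since $Z$ vanishes on $U$, it is an $F$-linear combination of at most $n$ independent forms $\Lambda_q$ of this kind. By Cramer's rule,
$$\Theta Z=\sum_q\Theta_q\Lambda_q,$$
where $\Theta\neq0$ and the $\Theta_q$ are determinants of order at most $n$ in the coefficients of $Z$ and of the $\Lambda_q$. They too involve only degrees in a bounded interval. Evaluating at $g$ and comparing lowest degrees, we see that every $\gamma\in\supp Z(g)$ has $\varphi(\gamma)\geq s-O(1)$.

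Each such $\gamma$ is the product of an element of bounded height and an element of $\Gamma_\Sigma$. So \eqref{Ephi} gives $v(\gamma)\geq s/C_1-O(1)$. By the second identity in \eqref{Eid}, it follows that $v(\tilde z_k)\geq s/C_1-O(1)$ for all $k$. For a large enough constant $s$ this contradicts \eqref{Enonzero}. We fix such an $s$.

\emph{Step 3: construction of $z'$.} Let $\tau\leq s$. Every class occurring in $\rho_{j,\tau}$ is the product of an element of bounded height and an element of $\Gamma_\Sigma$ of degree at most $s+O(1)$. By \eqref{Ephi} and \eqref{Esize}, the entries of $\rho_{j,\tau}$ have bounded height.

Choose a basis $\rho_1,\rho_2,\dots$ of $V$ among these vectors. The dimension $n$ is bounded, so Cramer's rule gives a basis of the annihilator of $V$, and then a basis of $U$, with entries of bounded height. By Step 2, some vector $u$ in this basis of $U$ has
$$z':=(\zeta_0(u),\dots,\zeta_D(u))\neq0 .$$
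The entries of $z'$ have bounded height. By Cramer's rule again, each $M^ju$ is a combination of the $\rho_q$ with coefficients of bounded height. So \eqref{Erho} and \eqref{Eliou} give $v(f\cdot M^ju)\geq T-O(1)$. By \eqref{Eid}, $v(\sum_k\tilde y_kz'_k)\geq T-O(1)$. Replacing $\tilde y_k$ by $y_k$ preserves this bound, and \eqref{Egoal} follows.
\end{proof}

It remains to identify the algebraic elements of our fields.

\begin{Claim}\label{Calg}
Every algebraic number in $\mathcal K(\langle\beta\rangle)$ belongs to $K$.
\end{Claim}
\begin{proof}
Let $x=y/y'$ be algebraic, where $y,y'\in\mathcal C(\langle\beta\rangle)$ and $y'\neq0$. Then $x\in K'$. Suppose that $x\notin K$. Take $\ell_i=i$, and apply Lemma \ref{Lbasis} to the union of the dictionaries of $y$ and $y'$. For every $T$ we obtain $P_j,P'_j\in R$ with
$$v\Big(Qy-\sum_je_jP_j\Big)\geq T-O(1),\qquad v\Big(Qy'-\sum_je_jP'_j\Big)\geq T-O(1),$$
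where $Q$, the $e_j$ and the implied constants do not depend on $T$. Since $y=xy'$, we have $v(\sum_je_j(P_j-xP'_j))\geq T-O(1)$. By Claim \ref{CA}, $v\geq T-O(1)$ on the support of each $P_j-xP'_j$.

As $1$ and $x$ are linearly independent over $K$, this support contains $\supp P'_j$. Hence $v(P'_j)\geq T-O(1)$, and so $v(y')\geq T-O(1)$. For large $T$ this contradicts $v(y')=0$.
\end{proof}

\textbf{Proof of Theorem \ref{T3}} Write $x=y/y'$ with $y,y'\in\mathcal C(\langle\beta\rangle)$ and $y'\neq0$. By assumption $\sum_{k=0}^Dz_kx^k=0$ for some $z_k\in\mathcal C(\Sigma)$, not all zero. Apply Claim \ref{Cmain} with $\mathcal L=\mathbb N$ and $y_k=y^k(y')^{D-k}$. Since $\sum_ky_kz'_k=(y')^D\sum_kz'_kx^k$, the hypothesis of Lemma \ref{Lgel} holds. So $x$ is algebraic, and $x\in K$ by Claim \ref{Calg}. \qed

\section{Proof of Theorems \ref{T1} and \ref{T2}}\label{S5}
The following observation is the reason that independence in pairs suffices.

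\begin{Lemma}\label{Lext}
Let $\beta_1,\dots,\beta_k$ be pairwise independent numbers of modulus greater than $1$. Then one of them has no positive power in the semigroup generated by the others.
\end{Lemma}
\begin{proof}
Let $G$ be the group they generate, and extend $\log|\cdot|$ linearly to $G\otimes\mathbb R$. The rays through the $\beta_j$ meet the hyperplane $\log|\cdot|=1$ in $k$ points, which are distinct by pairwise independence. A relation $\beta_j^n=\prod_{q\neq j}\beta_q^{n_q}$ with $n>0$ and $n_q\geq0$ writes the $j$-th point as a convex combination of the others. So any vertex of their convex hull has the required property.
\end{proof}

\textbf{Proof of Theorem \ref{T2}} For part (1), let $K$ be the field generated by $\beta_j$ and the letters of $\mathbf d^{(j)}$. Then $x_j\in\mathcal C(\langle\beta_j\rangle)$ by Lemma \ref{Lwords}, and we apply Theorem \ref{T3} with $\Sigma=\{1\}$.

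For part (2), let $K$ contain all the bases and all the letters. We may assume that every $x_j$ is transcendental, and we argue by induction on $k$. By Lemma \ref{Lext}, after reordering, the semigroup $\Sigma$ generated by $1,\beta_2,\dots,\beta_k$ contains no positive power of $\beta_1$. By Lemma \ref{Lwords}, $x_1\in\mathcal C(\langle\beta_1\rangle)$ and $x_2,\dots,x_k\in\mathcal C(\Sigma)$. Since $x_1\notin K$, Theorem \ref{T3} shows that $x_1$ is transcendental over $K(x_2,\dots,x_k)$. This completes the induction. \qed

\medskip
\textbf{Proof of Theorem \ref{T1}} We may assume that $x\in(0,1)$. If the $\limsup$ were finite, then $x_1=x_2=x$ would contradict Theorem \ref{T2}.

Now suppose only that the $\liminf$ is finite. Complexity functions are non-decreasing, so there are a constant $C$ and an infinite set $\mathcal L$ with $p_a(x,2\ell)+p_b(x,2\ell)\leq C\ell$ for all $\ell\in\mathcal L$. By Lemma \ref{Lwords} with $K=\mathbb Q$, the number $x$ is both $\langle a\rangle$-compressible and $\langle b\rangle$-compressible along $\mathcal L$. Apply Claim \ref{Cmain} with $\beta=a$, $\Sigma=\langle b\rangle$, $(y_0,y_1)=(x,1)$ and $(z_0,z_1)=(1,-x)$.

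We obtain a constant $C'$ such that for every $T$ and all large $\ell\in\mathcal L$ there are rationals $z'_0,z'_1$, not both zero and of height at most $C'\ell$, with $|z'_0x+z'_1|\leq e^{-T\ell}$. If $T>C'$ then $z'_0\neq0$. So $x$ is within $e^{-(T-C')\ell}$ of a rational number with denominator at most $e^{2C'\ell}$. As $T$ is arbitrary, $x$ is a Liouville number. \qed

\section{Morphic words and expansions of integers}\label{S6}
Let $\theta$ be a substitution sending each letter of a finite alphabet to a non-empty word. Suppose that $\theta(o)$ begins with the letter $o$, and that the length $|\theta^n(o)|$ is comparable to $(n+1)^\kappa\lambda^n$ for some $\kappa\geq0$ and $\lambda>1$. The words $\theta^n(o)$ converge to a fixed point $s_1s_2\dots$ of $\theta$. Its image under a map from the alphabet to $K$ is a \emph{morphic word of exponential growth}. This class contains the automatic words, and also words of quadratic complexity. In integer bases, the irrational values of such words are known to be transcendental \cite{ACL}.

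For this class we can allow any number of words in each base. Let $\mathcal M(\beta)$ be the field generated over $K$ by the values of all such words in base $\beta$.

\begin{theorem}\label{T4}
Let $\beta_1,\dots,\beta_k\in K$ be pairwise independent, of modulus greater than $1$. Then every algebraic number in $\mathcal M(\beta_j)$ lies in $K$, and the fields $\mathcal M(\beta_1),\dots,\mathcal M(\beta_k)$ are linearly disjoint over $K$. Moreover, Theorem \ref{T2} remains true if each word either has linear complexity or is morphic of exponential growth.
\end{theorem}
\begin{proof}
Let $x$ be the value in base $\beta$ of such a word. Given $\ell$, let $n\geq0$ be minimal with $|\theta^n(o)|\geq\ell$. Every letter $c$ of the fixed point occurs in some $\theta^q(o)$, so $|\theta^n(c)|=O(\ell)$. Let $A_c$ be the value of the image of $\theta^n(c)$, and put $u_c=\beta^{-|\theta^n(c)|}$. The fixed point equals $\theta^n(s_1)\theta^n(s_2)\dots$, so
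\begin{equation}\label{Emorph}
x=\sum_cA_c\Phi_c(u),\qquad\Phi_c(u)=\sum_{t:\,s_t=c}u_{s_1}\cdots u_{s_{t-1}} .
\end{equation}
Here $h(A_c)=O(\ell)$, and the power series $\Phi_c$ do not depend on $\ell$. The terms with $t>|\theta^q(o)|$ are distinct powers of $1/\beta$, with exponents at least $|\theta^{n+q}(o)|$, which is at least a constant times $\lambda^q\ell$. Hence $x\in\mathcal C(\langle\beta\rangle)$. The first and last assertions now follow from Claim \ref{Calg} and from the proof of Theorem \ref{T2}.

For linear disjointness, by Lemma \ref{Lext} and induction it is enough to prove the following. Let $\beta,\Sigma$ be as in Theorem \ref{T3}, and let $y_0,\dots,y_D$ be polynomials over $K$ in morphic values in base $\beta$. If $\sum_qy_qz_q=0$ with $z_q\in\mathcal C(\Sigma)$ not all zero, then the $y_q$ are linearly dependent over $K$.

Apply Claim \ref{Cmain} with $T=1,2,\dots$. This gives a sequence of scales and $z'\in L^{D+1}\setminus\{0\}$ with $v(\sum_qy_qz'_q)=\infty$. Expand the $y_q$ by \eqref{Emorph}, and apply Lemma \ref{Lbasis} to the finitely many coefficients that arise. We get an exact identity of sequences
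$$Q\sum_qy_qz'_q=\sum_je_j\Psi_j ,$$
where each $\Psi_j$ is an $R$-linear combination of finitely many products of series $\Phi_c(u)$. For every $T$, only finitely many terms of $\Psi_j$ have $v\leq T$, and a sufficiently long truncation leaves an error with $v\geq T$. Applying Claim \ref{CA} to these truncations shows that, for each $\gamma\in\Gamma$, the terms of $\Psi_j$ of class $\gamma$ add up to zero.

The finitely many monomials $u_c$, and the finitely many coefficients from $R$, are Laurent polynomials over $K$ in some $t_1,\dots,t_r$ as in Section \ref{S3}. Choose an index $i$ at which these expressions and the displayed identity hold, and at which $Q$ and $z'$ are non-zero. At this index, $\Psi_j$ is an absolutely convergent series. Grouping its terms according to the power of $t$ shows that its sum is zero. So the $i$-th term of $z'$ is a non-trivial $K$-linear relation between the $y_q$.
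\end{proof}

Finally, we turn to finite expansions. For $N\in\mathbb N$ let $\delta_b(N)=\max_np(\mathbf d,n)/n$, where $\mathbf d$ is the finite word of digits of $N$ in base $b$.

\begin{theorem}\label{T5}
If $a,b\geq2$ are independent integers, then $\delta_a(N)+\delta_b(N)\to\infty$ as $N\to\infty$.
\end{theorem}

A word with $k$ non-zero digits has at most $kn+1$ blocks of length $n$. So Theorem \ref{T5} contains the theorem of Senge and Straus \cite{SS} that only finitely many integers have boundedly many non-zero digits in both bases. For the binary digits of powers of $3$, compare the recent work of Bugeaud \cite{Bug}.

\begin{proof}
Suppose that both quantities are bounded along a sequence $N=(N_i)$ tending to infinity. Fix $\epsilon>0$, and take $\ell_i=\lceil\epsilon\log N_i\rceil$, $K=\mathbb Q$, and $G$ generated by $a$ and $b$. Then $N\in L$ and $H(N)=1/\epsilon$. Below, ``bounded'' means bounded independently of $\epsilon$.

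Appending infinitely many zeros to a finite word creates at most $n$ new blocks of length $n$. So Lemma \ref{Lwords} applies to the digits of $N_i$ followed by zeros, in either base. In its proof the zero block is periodic, hence selected. Thus \eqref{Eword} is a finite sum with $O(1+1/\epsilon)$ non-zero terms. Multiplying by a power of the base, we obtain
$$N=\sum_\mu A_\mu f_\mu=\sum_\nu B_\nu g_\nu ,$$
with boundedly many $A_\mu,B_\nu\in L$ of bounded height. Here $f_\mu,g_\nu\in R$ are supported on classes of powers of $a$ and of $b$, respectively.

Apply Lemma \ref{Lbasis} to the $A_\mu$ and $B_\nu$. Both expressions give $QN=\sum_je_jP_j$, with the same $P_j\in R$ because the $e_j$ are independent. So every $\gamma\in\supp P_j$ can be written as $\gamma'\gamma_a$ and as $\gamma''\gamma_b$, where $\gamma',\gamma''$ have bounded height and $\gamma_a,\gamma_b$ are classes of powers of $a$ and of $b$. Then $H(\gamma_a/\gamma_b)$ is bounded.

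By independence there is $c>0$ with $h(a^mb^{-n})\geq c(|m|+|n|)$ for all $m,n\in\mathbb Z$. Hence $H(\gamma_a)$ is bounded, and so is $H(\gamma)$. By \eqref{Esize}, $H(N)$ is bounded. For small $\epsilon$ this contradicts $H(N)=1/\epsilon$.
\end{proof}

\end{document}
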